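\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathfrak{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Degrees of Unirational Parametrizations of Moduli Spaces of Semistable $E_8$-Bundles on Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $C$ be a smooth connected complex projective curve of genus $g\geq 3$. For a simple, simply-connected group $G$, let $\M_C(G)$ be the moduli space of semistable principal $G$-bundles on $C$. Kumar-Narasimhan-Ramanathan [KNR] proved that this variety is unirational. Whether such moduli spaces are rational is an old question, first raised for vector bundles. The answer is positive for vector bundles with fixed determinant of degree prime to the rank (King-Schofield [KS]), for parabolic vector bundles with fixed determinant and full flags (Boden-Yokogawa [BY]), and for certain twisted symplectic bundles (Biswas-Hoffmann [BH$_1$]). In search of an obstruction, Biswas-Hogadi-Holla computed the unramified Brauer groups of the moduli spaces for $SL(n)$ and $PGL(n)$ and found them to be zero ([BHH$_1$], [BHH$_2$]). We know of no published example in which $\M_C(G)$ is irrational.

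The distance of a unirational variety $W$ from rationality can be measured by the least degree $u(W)$ of a rational multisection of a dominant rational map $\PP^N\dashrightarrow W$. Every rational or stably rational variety has $u(W)=1$. The Hecke correspondence and [KS] show that $u(\M_C(SL(n)))\leq n$, whatever the genus. The purpose of this paper is to show that for $G=E_8$ this number grows exponentially with the genus. For a very general curve $C$ we prove that
\[ 3^{\lfloor g/8\rfloor}\;\leq\; u(\M_C(E_8))\;\leq\; c_0^{\,g-1}, \]
with an explicit constant $c_0$. In fact, $3^{\lfloor g/8\rfloor}$ divides the degree of every unirational parametrization, and this remains true for the moduli spaces of quasi-parabolic $E_8$-bundles (cf. Theorem~\ref{T:main}). In particular, for $g\geq 8$ none of these spaces is stably rational (cf. Corollary~\ref{C:irr}). The lower bound says nothing about $g\leq 7$ or about special curves.

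Here is a sketch of the argument. For an $E_8$-bundle $E$ and five points $p_1,\ldots,p_5$ of the curve, let $\Phi(E)$ be the cup product of the mod $3$ Rost invariants of the fibres $E_{p_j}$. We let the curve degenerate to a union of lines with trivalent dual graph $\Gamma$, and we work over fields of iterated Laurent series. The Rost invariant of $E$ then gives a flow $\rho$ on $\Gamma$ with values in the Brauer group. If the points $p_j$ are close to nodes, $\Phi(E)$ is essentially a product of five values of $\rho$.

If $\rho$ is ramified in a one-parameter family, the generic fibre of the bundle reduces, up to an extension of degree prime to $3$, to $SL(9)/\mu_3$ or to $(E_6\times SL(3))/\mu_3$. The point is that the same subgroup must serve at all the vertices of $\Gamma$. In the first case $\rho(e)^2=0$ for every edge $e$. In the second case a product of three values of $\rho$ vanishes on a subgraph made of two copies of $K_{3,3}$. Therefore $\Phi$ is constant along rational curves (cf. Proposition~\ref{P:residue}). On the other hand, by using different subgroups at different vertices, we construct a bundle with $\Phi(E)\neq 0$ (cf. Proposition~\ref{P:bundle}). All this fits into a graph of genus $8$, and $\lfloor g/8\rfloor$ independent copies give the lower bound. The upper bound comes from Hecke modifications and the Verlinde formula (cf. Proposition~\ref{P:upper}).

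Several ideas are borrowed. Unramified classes as obstructions to rationality go back to Artin-Mumford [AM] and Colliot-Th\'el\`ene--Ojanguren [CO], and they were combined with degenerations by Schreieder [Sc]. Testing rationality by $R$-equivalence over larger fields, in particular over Laurent series fields, goes back to Platonov [P] and Colliot-Th\'el\`ene--Sansuc [CS]. Residues of the Rost invariant were studied by means of Bruhat-Tits theory by Gille [Gi]. The subgroup $(\ZZ/3)^5$ of Section 4 appears in Griess's classification [Gr], and our bundle is built with the patching theorem of Harbater-Hartmann-Krashen [HHK].

\section{The Main Theorem and its Proof}

From now on, $G$ is the Chevalley group of type $E_8$ and $\M_C=\M_C(G)$. The stack $\Bun_G$ of $G$-bundles on $C$ is smooth and irreducible. As $G$ has trivial centre and $g\geq 3$, the stable bundles without automorphisms form a nonempty open substack, which is also an open subvariety $\M_C^{rs}$ of $\M_C$ (cf. [BH$_2$, Proposition 2.3 and Theorem 2.5]). Let $\mathcal E$ be the universal bundle on $C\times\M_C^{rs}$.

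\begin{definition}
Let $q_1,\ldots,q_n$ $(n\geq 0)$ be distinct points of $C$ and let $P_1,\ldots,P_n$ be parabolic subgroups of $G$. The fibre product $\N$ of the flag bundles $\mathcal E_{q_j}/P_j$ over $\M_C^{rs}$ is called a {\it quasi-parabolic moduli space}. For $n=0$ it is birational to $\M_C$.

Let $f:\PP^N\dashrightarrow W$ be a dominant rational map, regarded as a morphism on its domain of definition. A {\it multisection} of $f$ is a closed point of its generic fibre. We denote by $u(W)$ the least degree of a multisection, for all $N$ and $f$. Thus, $u(W)=1$ means that $W$ is retract rational in the sense of Saltman [Sa].
\end{definition}

Put $c_0=\prod_{\alpha>0}(2\pi\hgt\alpha)^2$, where $\alpha$ runs over the positive roots of $G$ and $\hgt\alpha$ is the height. Our main result is the following.

\begin{theorem}\label{T:main}
Let $C$ be a very general complex curve of genus $g\geq 3$ and let $\N$ be any quasi-parabolic moduli space on $C$. Then every multisection of every dominant rational map $\PP^N\dashrightarrow\N$ has degree divisible by $3^{\lfloor g/8\rfloor}$. Moreover,
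\[ 3^{\lfloor g/8\rfloor}\leq u(\M_C)\leq c_0^{\,g-1}. \]
\end{theorem}

Here `very general' means that $C$ lies over the generic point of the moduli space of curves over $\QQ$.

\begin{corollary}\label{C:irr}
For a very general curve of genus $g\geq 8$, neither $\M_C$ nor any quasi-parabolic moduli space is retract rational. In particular, they are not stably rational.
\end{corollary}

All the fields below contain $\CC$. We write $H^i(F)$ for the Galois cohomology group $H^i(F,\ZZ/3)$ and identify $\ZZ/n$ with $\mu_n$ by means of $e^{2\pi i/n}$. The class of $a\in F^*$ in $H^1(F)$ is written $(a)$, and a {\it symbol} is a product of such classes. The ring $H^*(F)$ is generated in degree one [V], and $H^2(F)$ is the $3$-torsion of the Brauer group.

Let $r:H^1(F,G)\to H^3(F)$ be the $3$-primary part of the Rost invariant [GMS]. It is functorial in $F$ and vanishes on the trivial torsor. For a torsor over a discrete valuation ring containing $\CC$, the invariant of the generic fibre is unramified and specializes to that of the closed fibre (cf. [GMS, Part I, $\S\S$11--12]).

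\begin{definition}\label{D:laurent}
For a field $\kappa$, put $\kappa\{t\}=\bigcup_n\kappa((t^{1/n}))$. The field $k=\CC\{t\}$ is algebraically closed. A {\it Laurent field} is an extension of $k$ of the form
\[ L=\CC((u_1))\cdots((u_a))\{t\}((u_{a+1}))\cdots((u_b)). \]
The field obtained by replacing $\CC$ with $\kappa$ in this expression is denoted by $L_\kappa$. Let $U$ be the $\FF_3$-vector space with basis $(u_1),\ldots,(u_b)$. We will use the following standard facts.

\smallskip
(L1) $\Gal(L_\kappa)=\hat\ZZ^b\times\Gal(\kappa)$ and $H^*(L_\kappa)=\wedge U\otimes H^*(\kappa)$. Each $\mu\in U^*$ thus defines a contraction $\iota_\mu$, which is an antiderivation of $H^*(L_\kappa)$ vanishing on $H^*(\kappa)$.

(L2) A finite extension of $L_\kappa$ is of the form $L'_{\kappa'}$, with $\kappa'$ finite over $\kappa$. A finite extension $L'$ of $L$ is $k$-isomorphic to a Laurent field. Hence the kernel of $H^*(L)\to H^*(L')$ is the ideal generated by its part $U_0$ of degree one. By Kummer theory, $3^{\dim U_0}$ divides $[L':L]$.

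(L3) An element of rank $2j$ of $\wedge^2U$ has index $3^j$ over $L$. If $\xi_1,\xi_2\in U$ are linearly independent, then $\xi_1\cdot(x)+\xi_2\cdot(1-x)$ has index $9$ over $L_{\CC(x)}$. The corresponding products of symbol algebras are, respectively, totally ramified and semiramified division algebras (cf. [TW]).
\end{definition}

Assume now that $m:=\lfloor g/8\rfloor\geq 1$.

\begin{definition}\label{D:graph}
Take two copies of $K_{3,3}$. The first has edges $e_{ij}$ from $A_i$ to $B_j$ and the second has edges $e'_{ij}$ from $A'_i$ to $B'_j$, for $1\leq i,j\leq 3$. Redirect $e_{11}$ to end at $B'_1$ and $e'_{11}$ to end at $B_1$, and then subdivide $e'_{11}$ by a vertex $R$. The resulting graph $\Delta$ has first Betti number $7$.

Take $m$ copies $\Delta_1,\ldots,\Delta_m$ of $\Delta$, and $g-7m\geq m$ further vertices, each carrying a loop. Join these vertices and the $m$ vertices $R$ by a tree which has them as its leaves and is trivalent elsewhere. We get a connected trivalent graph $\Gamma$ with first Betti number $g$. To each $\Delta_\nu$ we assign a different loop, which we orient and call $e_0$.

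A {\it flow} on $\Gamma$ is a function on the oriented edges, with values in an abelian group, which changes sign with the orientation and has sum zero on the edges leaving each vertex.
\end{definition}

Let $C_0$ be the stable curve with dual graph $\Gamma$ all of whose components $C_v$ are rational. On the normalization of $C_v$ we use a coordinate $x$ which puts the three branches of nodes at $0,1,\infty$. The base of the universal deformation of $C_0$ over $\bar\QQ$ is a power series ring in one parameter $t_e$ for each node. Put $t_e=\gamma_et$, where the $\gamma_e\in\CC$ are algebraically independent. We get a stable curve $\mathcal C$ over $\CC[[t]]$, with local equation $XY=t$ at each node.

The substitution $t_e=\gamma_et$ is injective on $\bar\QQ[[t_e]]$, so $\mathcal C_k$ lies over the generic point of the moduli space of curves over $\QQ$. Hence every very general complex curve is carried to $\mathcal C_k$ by an abstract isomorphism of fields $\CC\simeq k$. It therefore suffices to prove the first assertion of Theorem~\ref{T:main} for $\mathcal C_k$. Except in Proposition~\ref{P:upper} and its proof, we now take $C=\mathcal C_k$.

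\begin{definition}\label{D:phi}
Identify the completed local ring of $\mathcal C$ at the generic point of $C_v$ with $\CC(x)[[t]]$. This gives a point $p_v\in C(\CC(x)\{t\})$. If $e$ is an edge leaving $v$, then $\CC(x)\subset\CC((X))$, where $X$ is the coordinate on the corresponding branch.

To each $\Delta_\nu$ attach fifteen variables
\[ a_1,\,a_2,\,a'_2,\;b_1,\,b_2,\,b'_2,\;c_1,\,d_1,\,c_2,\,d_2,\;s_1,\ldots,s_5, \]
the index $\nu$ being suppressed. Let $F_0$ be the iterated Laurent series field over $\CC$ in these $15m$ variables, taken in this order, and put $K=F_0\{t\}$. Let $p(e,s_j)\in C(K)$ be the image of $p_v$ under the embedding $\CC((X))\to F_0$, $X\mapsto s_j$. Put
\[ p_1=p(e_{11},s_1),\ \ p_2=p(e_{22},s_2),\ \ p_3=p(e'_{22},s_3),\ \ p_4=p(e_0,s_4),\ \ p_5=p(e_0,s_5). \]
For a field $F\supset K$ and a $G$-bundle $E$ on $C_F$, define
\[ \Phi_\nu(E)=r(E_{p_1})\cdots r(E_{p_5})\in H^{15}(F),\qquad 1\leq\nu\leq m. \]
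\end{definition}

\begin{proposition}\label{P:residue}
Let $L^0$ be a Laurent field containing $K$ as a $k$-subalgebra, and let $E$ be a $G$-bundle on $C_{L^0((z))}$. Then the residue of $\Phi_\nu(E)$ in $H^{14}(L^0)$ is zero.
\end{proposition}

The proof occupies Section 3, after some preparation in Section 2.

\begin{proposition}\label{P:bundle}
Let $q_1,\ldots,q_n\in C(k)$. There is a $G$-bundle $E$ on $C_K$ such that the fibres $E_{q_j}$ are trivial and, for every $\nu$, $\Phi_\nu(E)$ is up to sign the product of the classes of the fifteen variables attached to $\Delta_\nu$.
\end{proposition}

This bundle is constructed in Section 4.

\begin{proposition}\label{P:upper}
For every complex curve $C$ of genus $g\geq 3$, there is a generically finite dominant rational map $\PP^{248(g-1)}\dashrightarrow\M_C$ of degree at most $c_0^{\,g-1}$.
\end{proposition}

This is proved in Section 5.

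\begin{proof}[Proof of Theorem~\ref{T:main}]
In view of Proposition~\ref{P:upper}, only the divisibility has to be proved. Let $f:\PP^N\dashrightarrow\N$ have a multisection of degree $d$. There are nonempty open subsets $V\subset\PP^N$ and $\N_0\subset\N$, with $f:V\to\N_0$ a morphism, and a closed subscheme $Z\subset V$ which is finite and flat of degree $d$ over $\N_0$.

The variety $\N_0$ is open in the stack of all quasi-parabolic bundles, which is smooth and irreducible. The bundle $E$ of Proposition~\ref{P:bundle} lifts to a $K$-point of this stack, and this point lifts to a smooth chart (cf. [LM, Th\'eor\`eme 6.3]). A general formal arc through it gives a point $P\in\N_0(L)$, where $L=K((z_0))$. Torsors over $K[[z_0]]$ are constant, so $\Phi_\nu(P)$ is the image of $\Phi_\nu(E)$ in $H^{15}(L)$.

Let $Q$ be a point of the fibre $Z_P$ and let $L'$ be its residue field. We claim that
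\[ \Phi_\nu(P)=0\ \text{ in }H^{15}(L'),\quad\text{for all }\nu. \tag{1} \]
Choose $Q_0\in V(k)$ and a linear map $\mathbb A^1_{L'}\to\PP^N$ sending $0$ to $Q_0$ and $1$ to $Q$. We get a family of $G$-bundles parametrized by an open subset of $\mathbb A^1_{L'}$ containing $0$ and $1$, and hence a class $\Phi_\nu\in H^{15}(L'(y))$. The completion of $L'(y)$ at a closed point of $\mathbb A^1_{L'}$ is of the form $L^0((z))$, where $L^0$ is a Laurent field by (L2). By Proposition~\ref{P:residue}, all the residues of our class vanish. So it is constant (cf. [GMS, Part I, $\S$9]), and its values at $0$ and $1$ agree.

The bundle at $0$ is defined over $k$. Its fibres at the points $p_j$ are therefore defined over $k$ or over $k(C)$, and $H^3$ vanishes for both fields. So the value at $0$ is zero, which proves (1).

Let $U_\nu\subset H^1(L)$ be the span of the fifteen variables attached to $\Delta_\nu$, and let $U_0$ be the kernel of $H^1(L)\to H^1(L')$. By (1) and (L2), $U_0\cap U_\nu\neq 0$ for every $\nu$. The sum of the $U_\nu$ is direct, so $\dim U_0\geq m$, and $3^m$ divides $[L':L]$. This holds for every point of $Z_P$. Hence $3^m$ divides $d$.
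\end{proof}

\section{The Rost Invariant over Laurent Fields}

Let $\sigma\in G(\CC)$ have finite order $n$, let $H$ be its centralizer, and let $\zeta\in H^1(\kappa,H)$. For $F\supset\kappa$ and $y\in F^*$, the Kummer cocycle of $y$ takes values in $\mu_n\simeq\langle\sigma\rangle$, which is central in $H$. We denote by $\zeta(\sigma,y)\in H^1(F,G)$ the class of its product with $\zeta$.

For a variable $z$, the torsor $\zeta(\sigma,z)$ is defined over $\kappa[z,z^{-1}]$. Its invariant is thus unramified on $\mathbb G_m$, so that
\[ r(\zeta(\sigma,z))=r(\zeta)+(z)\cdot w,\quad\text{for a unique } w\in H^2(\kappa). \tag{$*$} \]

\begin{lemma}\label{L:dichotomy}
If $w\neq 0$, then one of the following holds.

\smallskip
{\rm (I)} The index of $w$ divides $9$, and $r(\zeta(\sigma,z))$ vanishes over every field $F\supset\kappa(z)$ which splits $w$.

{\rm (II)} The index of $w$ is $3$, and for every field $F\supset\kappa(z)$ which splits $w$, the class $r(\zeta(\sigma,z))$ becomes a symbol over an extension of $F$ of degree prime to $3$.
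\end{lemma}

\begin{proof}
We have $\zeta(\sigma,z)=\zeta(\sigma^j,z^{1/j})$. If $3\nmid j$, adjoining $z^{1/j}$ is an extension of degree prime to $3$. We may thus assume that $n$ is a power of $3$.

The group $H$ is connected and reductive, and its Dynkin diagram is obtained by deleting some vertices from the affine diagram of $E_8$. The component group of its centre $Z(H)$ is cyclic, of order the greatest common divisor of the deleted marks, which is at most $6$. So $\sigma=\sigma'\sigma''$, with $\sigma'\in Z(H)$, $\sigma'^3=1$ and $\sigma''\in Z(H)^0$. By Hilbert's Theorem 90 for the torus $Z(H)^0$, we have $\zeta(\sigma,z)=\zeta(\sigma',z)$. Hence we may assume that $\sigma^3=1$.

If $Z(H)$ is now connected, the same argument gives $w=0$. There remain the two vertices with mark $3$, for which
\[ H=SL(9)/\mu_3\quad\text{or}\quad H=(E_6\times SL(3))/\mu_3. \]
Let $\beta\in H^2(\kappa)$ be the obstruction to lifting $\zeta$ to the simply-connected cover of $H$. It is the class of an algebra of degree $9$, respectively $3$. The element $\sigma$ lifts to the centre of the factor $SL(9)$, respectively $SL(3)$, and this factor has no nontrivial torsors over a field. So, over any $F\supset\kappa(z)$ which splits $\beta$, we have $\zeta(\sigma,z)=\zeta$ in $H^1(F,G)$. This torsor is trivial in the first case and is induced from $E_6$ in the second.

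Take $F=\kappa'(z)$, where $\kappa'$ is the function field of the Severi-Brauer variety of $\beta$. Then ($*$) shows that $\kappa'$ splits $w$. By Amitsur's theorem, $w=\pm\beta$. This gives (I) in the first case.

In the second case, recall that $H^1(F,F_4\times\mu_3)\to H^1(F,E_6)$ is surjective, where $\mu_3$ is the centre of $E_6$ (cf. [Ga, $\S$9]). Inside $G$, this $\mu_3$ lies in the factor $SL(3)$, which commutes with $F_4$. So our torsor is induced from $F_4$. Its invariant is then a multiple of the Serre-Rost invariant of an Albert algebra. After an extension of degree at most $2$, the algebra is a first Tits construction and the invariant is a symbol (cf. [KMRT, $\S\S$39--40]). This gives (II).
\end{proof}

By Chernousov-Gille-Reichstein [CGR, Theorem 1.1], there is a finite subgroup $S\subset G(\CC)$ such that $H^1(F,S)\to H^1(F,G)$ is surjective for every $F\supset\CC$. Since $\Gal(\kappa((z)))=\hat\ZZ\times\Gal(\kappa)$, it follows that {\it every $G$-torsor over $\kappa((z))$ is of the form $\zeta(\sigma,z)$}.

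In the rest of this section, $L$ is a Laurent field and $U=H^1(L)$.

\begin{lemma}\label{L:contraction}
Let $r$ be the invariant of a $G$-torsor over $L_\kappa$ and let $\mu\in U^*$. Then the index of $\iota_\mu r$ divides $9$. If it equals $9$, then

\smallskip
{\rm (a)} $r$ vanishes over every extension of $L_\kappa$ which splits $\iota_\mu r$;

{\rm (b)} $r$ does not become a symbol over any extension of degree prime to $3$.
\end{lemma}

\begin{proof}
We may assume that $\mu\neq 0$. Choose a basis $v_1,\ldots,v_{b-1},z$ of the group of monomials in the $u_i$ such that $\mu$ vanishes on the classes $(v_i)$. The torsor is given by a homomorphism $\hat\ZZ^b\times\Gal(\kappa)\to S$. It is therefore of the form $\zeta(\sigma,z)$, with $\zeta$ defined over $\kappa_1=\kappa(v_1,\ldots,v_{b-1})$. The antiderivation $\iota_\mu$ kills the image of $H^1(\kappa_1)$, and hence that of $H^*(\kappa_1)$. By ($*$), $\iota_\mu r=\pm w$. The first assertion and (a) now follow from Lemma~\ref{L:dichotomy}.

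An extension $L'_{\kappa'}$ of degree prime to $3$ induces an isomorphism from $U$ to $H^1(L'_{\kappa'})/H^1(\kappa')$, so $\iota_\mu$ extends to it. A symbol of degree $3$ can be written so that $\mu$ kills two of its entries. Its contraction is then a symbol of degree $2$, which has index at most $3$. As the index of $\iota_\mu r$ is not changed by the extension, (b) follows.
\end{proof}

\begin{lemma}\label{L:edge}
Let $r\in\wedge^3U$ be the invariant of a $G$-torsor over $L$, and assume that $r\neq 0$. Then $h\wedge r=0$ for some nonzero $h\in U$.
\end{lemma}

\begin{proof}
Suppose first that some $w=\iota_\mu r$ is not decomposable. By (L3) and Lemma~\ref{L:contraction}, $w$ has rank $4$. Let $W\subset U$ be the $4$-dimensional subspace with $w\in\wedge^2W$, and choose a complement $W'$.

If $x,y\in W$ are independent and $x\wedge y\wedge w=0$, then the Kummer extension defined by $x$ and $y$ splits $w$. By Lemma~\ref{L:contraction}(a) and (L2), $x\wedge y\wedge r=0$. These elements $x\wedge y$ span the hyperplane $w^\perp\subset\wedge^2W$, so $w^\perp\wedge r=0$. It follows that the component of $r$ in $\wedge^iW\otimes\wedge^{3-i}W'$ vanishes for $i=0,1$ and lies in $w\otimes W'$ for $i=2$. Since $\wedge^3W=w\wedge W$, we get $r=h\wedge w$ for some $h$.

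Suppose next that all the $\iota_\mu r$ are decomposable. They form a linear space, so the corresponding planes meet pairwise. Hence these planes contain a common line $\FF_3h$ or lie in a common $3$-space. In the first case, the image of $r$ in $\wedge^3(U/\FF_3h)$ has no nonzero contraction, so $h\wedge r=0$. In the second case, $r$ is decomposable.
\end{proof}

The following consequence of (L2) will be used twice. Let $\xi\in U$ and $\rho\in\wedge^2U$.
\[ \begin{gathered}\text{If $\rho\cdot(X)$ vanishes over every extension of $L_{\CC((X))}$}\\ \text{which splits $\xi\cdot(X)$, then $\rho\in\xi\wedge U$.}\end{gathered} \tag{$**$} \]
Indeed, it suffices to use the Kummer extension defined by $\xi$.

\begin{lemma}\label{L:vertex}
Suppose that a $G$-torsor over $L_{\CC(x)}$ has invariant
\[ r=\rho_1\cdot(x)+\rho_2\cdot(1-x), \]
where $\rho_1,\rho_2\in\wedge^2U$ are linearly independent. Then $r$ does not become a symbol over any extension of degree prime to $3$. Moreover, $\rho_1=a\wedge b_1$ and $\rho_2=a\wedge b_2$ for some linearly independent $a,b_1,b_2\in U$.
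\end{lemma}

\begin{proof}
We first find $\mu\in U^*$ with $\iota_\mu\rho_1\wedge\iota_\mu\rho_2\neq 0$. If there is none, polarization gives
\[ \iota_\mu\rho_1\wedge\iota_{\mu'}\rho_2+\iota_{\mu'}\rho_1\wedge\iota_\mu\rho_2=0,\quad\text{for all }\mu,\mu'. \tag{1} \]
Choose $\mu_1,\mu_2$ such that $\iota_{\mu_1}\rho_1$ and $\iota_{\mu_2}\rho_1$ are independent. Then $\iota_{\mu_i}\rho_2=n_i\,\iota_{\mu_i}\rho_1$ for some scalars $n_i$, and $n_1=n_2$ by (1). Subtracting a multiple of $\rho_1$ from $\rho_2$, we may assume that $n_i=0$. By (1), every $\iota_\mu\rho_2$ is then a multiple of both $\iota_{\mu_1}\rho_1$ and $\iota_{\mu_2}\rho_1$. So $\rho_2=0$, a contradiction.

For such a $\mu$, the class $\iota_\mu r$ has index $9$ by (L3), and Lemma~\ref{L:contraction}(b) gives the first assertion. Now complete $\CC(x)$ at $0$, $1$ and $\infty$. By Lemma~\ref{L:contraction}(a) and ($**$), each of $\rho_1$, $\rho_2$ and $\rho_1+\rho_2$ is decomposable. Hence $\rho_1\wedge\rho_2=0$, and the two planes meet in a line.
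\end{proof}

\section{Proof of Proposition~\ref{P:residue}}

We begin by attaching a flow to each bundle. Below, $e_1,e_2,e_3$ denote the edges leaving a vertex $v$, corresponding to $x=0,1,\infty$.

\begin{lemma}\label{L:flow}
Let $L$ be a Laurent field containing $K$, let $U=H^1(L)$, and let $E$ be a $G$-bundle on $C_L$. There are $\omega\in\wedge^3U$ and a flow $\rho$ on $\Gamma$ with values in $\wedge^2U$ such that
\begin{align*}
r(E_{p_v})&=\omega+\rho(e_1)\cdot(x)+\rho(e_2)\cdot(1-x)&&\text{in }H^3(L_{\CC(x)}), \tag{1}\\
r(E_{p(e,s_j)})&=\omega+\rho(e)\cdot(s_j)&&\text{in }H^3(L). \tag{2}
\end{align*}
On the branch given by an edge $e$ leaving $v$, the class {\rm (1)} restricts to $\omega+\rho(e)\cdot(X)\in H^3(L_{\CC((X))})$.
\end{lemma}

\begin{proof}
The invariant of the generic fibre of $E$ is unramified on $C_L$. By the Gysin sequence, it comes from $H^3_{\rm et}(C_L,\ZZ/3)$. The K\"unneth formula and the vanishing of $H^2(k(C))$ show that it is of the form $\omega+\sum_i\rho_i\cdot\eta_i$, with $\omega\in H^3(L)$, $\rho_i\in H^2(L)$ and $\eta_i\in H^1_{\rm et}(C,\ZZ/3)$. By specialization,
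\[ r(E_p)=\omega+\textstyle\sum_i\rho_i\cdot\eta_i(p),\quad\text{for all } F\supset L\text{ and }p\in C(F). \]
It thus suffices to attach to each $\eta\in H^1_{\rm et}(C,\ZZ/3)$ an $\FF_3$-valued flow $n_\eta$ such that
\[ \eta(p_v)=n_\eta(e_1)\,(x)+n_\eta(e_2)\,(1-x)\quad\text{in }H^1(\CC(x)\{t\})=H^1(\CC(x)). \]
We can then take $\rho=\sum_in_{\eta_i}\rho_i$.

Represent $\eta$ by a rational function $\varphi$ on $C$ whose divisor is divisible by $3$. For a suitable $t'=t^{1/n}$, the function $\varphi$ is defined on $\mathcal C\otimes\CC[[t']]$, and its Weil divisor there is divisible by $3$. At a smooth point of $C_0$ the local ring is factorial, so $\varphi$ is a unit times a cube. Hence $\eta(p_v)$ is unramified outside $0,1,\infty$.

At a node, the completed local ring is $\mathcal O=\CC[[X,Y,t']]/(XY-t'^n)$. The ring $\mathcal O[1/t']$ is factorial, and its units are generated by $X$, $t'$ and $\mathcal O^*$. So $\varphi$ equals $X^it'^j$ times a cube, for some $i,j$. The residues on the two branches are then $i$ and $-i$. Therefore, the residues of the classes $\eta(p_v)$ form the required flow.
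\end{proof}

Observe that $\theta^3=0$ for every $\theta\in\wedge^2U$, since $\theta$ is a sum of commuting elements of square zero and the characteristic is $3$.

\begin{lemma}\label{L:omega}
If $\omega\neq 0$, then any product of four values of $\rho$ is zero, and $\Phi_\nu(E)=0$.
\end{lemma}

\begin{proof}
Let $D=\{u\in U:u\wedge\omega=0\}$. For each edge $e$, apply Lemma~\ref{L:edge} to the class $\omega+\rho(e)\cdot(X)$ over the Laurent field $L_{\CC((X))}$. If the resulting vector $h$ lies in $U$, then $h\in D$ and $\rho(e)\in h\wedge U$. Otherwise we may take $h=(X)+u$ with $u\in U$, and then $\omega=u\wedge\rho(e)$ and $0\neq u\in D$. In particular, $\omega=u_0\wedge\theta$ for some $u_0\in U$ and $\theta\in\wedge^2U$.

If $\omega$ is decomposable, then $\dim D=3$ and all the $\rho(e)$ lie in $D\wedge U$. If it is not, then $D=\FF_3u_0$ and all the $\rho(e)$ lie in $u_0\wedge U+\FF_3\theta$. In both cases, any product of four of them vanishes. Since $\omega^2=0$, the last assertion follows from equation (2) of Lemma~\ref{L:flow}.
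\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:residue}]
Put $L=L^0((z))$. Let $\lambda\in U^*$ be the $z$-adic valuation, so that the residue map is $\pm\iota_\lambda$. By Lemma~\ref{L:omega}, we may assume that $\omega=0$. Then
\[ \Phi_\nu(E)=\rho(e_{11})\,\rho(e_{22})\,\rho(e'_{22})\,\rho(e_0)^2\cdot(s_1)\cdots(s_5). \tag{1} \]
Put $\xi(e)=\iota_\lambda\rho(e)$. This is a flow with values in $U$.

Let $\kappa=L^0(C)$. The fibre of $E$ at the generic point in $C(\kappa)\subset C(\kappa((z)))$ is of the form $\zeta(\sigma,z)$. Let $w\in H^2(\kappa)$ be as in ($*$). The point $p_v\in C(L^0_{\CC(x)})$ lies over the generic point of $C_{L^0}$, since $x$ is transcendental over the residue field $\CC$ of $L^0$. So it defines embeddings $\kappa\to L^0_{\CC(x)}$ and $\kappa((z))\to L_{\CC(x)}$, which carry $\zeta(\sigma,z)$ to $E_{p_v}$. By ($*$), they carry $w$ to
\[ w_v=\iota_\lambda r(E_{p_v})=\xi(e_1)\cdot(x)+\xi(e_2)\cdot(1-x). \tag{2} \]
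If $w=0$, then $\xi=0$. Since $s_j\in L^0$, the residue of (1) is then zero. Otherwise Lemma~\ref{L:dichotomy} applies, and we show that the class (1) itself vanishes.

\smallskip
{\it Case} (I). Restrict to the branch given by $e_0$. By ($**$), $\rho(e_0)\in\xi(e_0)\wedge U$. Hence $\rho(e_0)^2=0$.

\smallskip
{\it Case} (II). Each $w_v$ has index at most $3$. By (2) and (L3),
\[ \text{the values of $\xi$ at any vertex span a space of dimension at most $1$.} \tag{3} \]
Call $v$ {\it thick} if $\rho(e_1)$ and $\rho(e_2)$ are linearly independent. At a thick vertex, $w_v\neq 0$ by (II) and the first assertion of Lemma~\ref{L:vertex}. By the second assertion, $\rho(e_i)=a_v\wedge b_i$ for $i=1,2$, with $a_v,b_1,b_2$ independent. Thus
\[ \xi(e_i)=\lambda(a_v)\,b_i-\lambda(b_i)\,a_v. \]
By (3), $\lambda(a_v)=0$. Therefore,
\[ \text{the values of $\xi$ at a thick vertex $v$ span the line $\FF_3a_v$.} \tag{4} \]

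A flow on $\Gamma$ vanishes on the tree of Definition~\ref{D:graph}. Hence it takes the same value on $e_{11}$ and on the two halves of $e'_{11}$. So it induces a flow on each of the two copies of $K_{3,3}$ from which $\Delta_\nu$ was built, with the same values at each of the six vertices. The edges on which a flow on $K_{3,3}$ is nonzero form a connected subgraph. Indeed, every component of this subgraph contains a cycle, and so at least four of the six vertices.

Consider the first copy. By (3) and connectedness, all the values of $\xi$ on it lie in one line $\FF_3a$. Suppose that it has a thick vertex. By (4), the values of $\rho$ at all its thick vertices lie in $a\wedge U$. At every other vertex the nonzero values of $\rho$ are proportional. By connectedness, all the $\rho(e_{ij})$ lie in $a\wedge U$, and so $\rho(e_{11})\rho(e_{22})=0$. If it has no thick vertex, then all the nonzero $\rho(e_{ij})$ are proportional.

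The same alternative holds for the second copy. Thus the class (1) can be nonzero only if $\rho(e_{22})$ and $\rho(e'_{22})$ are both multiples of $\rho(e_{11})$. In that case it vanishes because $\rho(e_{11})^3=0$.
\end{proof}

\section{Proof of Proposition~\ref{P:bundle}}

Let $\sigma\in SL(3)$ be the diagonal matrix whose entries are the three cube roots of unity, and let $\tau$ be a cyclic permutation matrix. Consider the following elements of $SL(9)/\mu_3\subset G$:
\[ \sigma_0=e^{2\pi i/9},\quad\sigma_1=\sigma\otimes1,\quad\tau_1=\tau\otimes1,\quad\sigma_2=1\otimes\sigma,\quad\tau_2=1\otimes\tau. \]
They generate a subgroup $(\ZZ/3)^5$. Five units $h,x_1,y_1,x_2,y_2$ of a $\CC$-algebra, matched with these generators in order, define a Kummer torsor under this subgroup. We denote the induced $G$-torsor by $T(h;x_1,y_1,x_2,y_2)$, and we put $T(h,x,y)=T(h;x,y,1,1)$.

\begin{lemma}\label{L:T}
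Over any field $F\supset\CC$, the following hold.

\smallskip
{\rm (a)} The torsors $T(1;x_1,y_1,x_2,y_2)$ and $T(h;x_1,1,x_2,1)$ are trivial, and $T(h;x,y,x_2,1)\simeq T(h,x,y)$.

{\rm (b)} The class of $T(h;x_1,y_1,x_2,y_2)$ is unchanged by monomial substitutions in the last four arguments which preserve the form $x_1\wedge y_1+x_2\wedge y_2$.

{\rm (c)} There is a universal sign $\epsilon$ such that
\[ r(T(h;x_1,y_1,x_2,y_2))=\epsilon\,(h)\cdot\bigl((x_1)(y_1)+(x_2)(y_2)\bigr). \]

{\rm (d)} If $a$ and $b$ lie in a subfield $F_2\simeq\CC((u))((u'))$ of $F$, then $T(a,b,y)\simeq T(b,a^{-1},y)$ for every $y\in F^*$.
\end{lemma}

\begin{proof}
As a representation of $SL(9)$, the Lie algebra of $G$ is $\mathfrak{sl}_9\oplus\wedge^3\CC^9\oplus\wedge^6\CC^9$. Let $J=\langle\sigma_1,\tau_1,\sigma_2,\tau_2\rangle\simeq(\ZZ/3)^4$. A lift to $SL(9)$ of a nontrivial element of $J$ has each cube root of unity as an eigenvalue of multiplicity $3$. So its trace on the Lie algebra is $-1+3+3=5$.

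(a) The centralizer of $J$ has a reductive Lie algebra $\mathfrak c$, of dimension $(248+80\cdot5)/81=8$. By Schur's lemma, $\mathfrak c\cap\mathfrak{sl}_9=0$, so $\sigma_0$ acts on $\mathfrak c$ without nonzero fixed vectors. Every automorphism of a nonzero semisimple Lie algebra has a nonzero fixed vector. Hence $\mathfrak c$ is a Cartan subalgebra, and $J$ lies in a maximal torus. The elements $\sigma_0,\sigma_1,\sigma_2$ lie in the diagonal torus. Finally, $\sigma_2$ lies in a torus of $1\otimes SL(3)$, which commutes with $\sigma_0,\sigma_1,\tau_1$. The three assertions now follow from Hilbert's Theorem 90.

(b) The inverse image of $J$ in $SL(9)$ is a Heisenberg group of exponent $3$. By the Stone-von Neumann theorem, its normalizer induces the full group $Sp(4,\FF_3)$ on $J$, and it centralizes $\sigma_0$.

(c) Twist $G$ by the cocycle defining $T(1;x_1,y_1,x_2,y_2)$, whose invariant is zero by (a). The Rost invariant is compatible with this twisting (cf. [Gi, Lemme 7]). The map $SL(9)\to G$ has Dynkin index $1$, and $SL(9)$ is twisted into $SL_1(A)$, where $A$ has class $\pm((x_1)(y_1)+(x_2)(y_2))$. Our torsor becomes the image of
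\[ h\in F^*/{\rm Nrd}(A^*)=H^1(F,SL_1(A)), \]
whose Rost invariant is $\pm(h)\cdot[A]$ (cf. [GMS, Part II, $\S$11]). The sign is universal, by specialization from the case of five independent variables.

(d) The centralizer $H$ of $\tau_1$ has dimension $(248+2\cdot5)/3=86$. The centralizers of elements of order $3$ have types $A_8$, $E_6A_2$, $D_7T_1$ and $E_7T_1$, so $H\simeq(E_6\times SL(3))/\mu_3$. The two torsors are $\zeta(\tau_1,y)$ and $\zeta'(\tau_1,y)$, where $\zeta,\zeta'\in H^1(F_2,H)$ are induced from $\langle\sigma_0,\sigma_1\rangle$ by the pairs $(a,b)$ and $(b,a^{-1})$.

By Bruhat-Tits [BT, 4.7], every simply-connected semisimple group over $F_2$ has trivial $H^1$. Hence the boundary map $H^1(F_2,H)\to H^2(F_2)$ is injective. On torsors induced from $(\ZZ/3)^2$, the boundary map is a cohomological invariant of degree $2$ over $\CC$. It is therefore a fixed multiple of the product of the two Kummer classes (cf. [Ga, $\S$6]). Since $(a)(b)=(b)(a^{-1})$, we get $\zeta=\zeta'$.
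\end{proof}

Let $\mathcal X=\mathcal C\otimes F_0[[t^{1/3}]]$. This is a normal projective curve over $F_0[[t^{1/3}]]$; let $\mathcal F$ be its function field. For a vertex $v$, let $\mathcal O_v$ be the $t$-adic completion of the ring of functions regular at all the points of $C_v\otimes F_0$ other than the nodes. For an edge $e$, let $\mathcal O_e$ be the completed local ring of $\mathcal X$ at the node. Let $\mathcal F_v$ and $\mathcal F_e$ be their fraction fields.

For a branch of $C_v$ at the node $e$, the {\it branch field} is the completion of $\mathcal F_e$ along that branch. It contains $\mathcal F_v$, and its residue field is $F_0((X))$ or $F_0((Y))$. We need the following result of Harbater-Hartmann-Krashen [HHK, Theorem 2.3 and $\S$3].

\begin{theorem}\label{T:patch}
Suppose given $G$-torsors over all the fields $\mathcal F_v$ and $\mathcal F_e$, such that over each branch field the two induced torsors are isomorphic. Then there is a $G$-torsor over $\mathcal F$ which induces all of them.
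\end{theorem}

\begin{proof}[Proof of Proposition~\ref{P:bundle}]
For each $\Delta_\nu$, put $a'_1=a_1$, $b'_1=b_1$ and
\[ a_3=(a_1a_2)^{-1},\quad b_3=(b_1b_2)^{-1},\quad a'_3=(a'_1a'_2)^{-1},\quad b'_3=(b'_1b'_2)^{-1}. \]
Choose the coordinates $x$ as follows. At $A_i$, the points $0,1,\infty$ correspond to the edges with indices $i1,i2,i3$. At $B_j$, they correspond to the edges with indices $1j,2j,3j$. The same rule applies at $A'_i$ and $B'_j$. At $R$ and at the vertex of $e_0$, the point $0$ is the outgoing edge, $\infty$ is the incoming edge, and $1$ is the edge of the tree.

Lift each $x$ to an element of $\mathcal O_v$ defined over $\CC[[t]]$. Then $x$ and $1-x$ are units of $\mathcal O_v$. At a node, let $X$ be the coordinate on the branch of the initial vertex of the edge and $Y$ the other one. Since $t$ is a cube, $Y=X^{-1}$ modulo cubes. Now assign torsors according to the following table.
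\[ \begin{array}{ll|ll}
\text{Vertex}&\text{Torsor}&\text{Edge}&\text{Torsor}\\ \hline
A_i&T(a_i;b_1,x,b_2,1-x)&e_{ij}&T(a_i,b_j,X)\\
B_j&T(b_j;a_1,x,a_2,1-x)&e'_{ij}&T(a'_i,b'_j,X)\\
A'_i&T(a'_i;b'_1,x,b'_2,1-x)&e_0&T(X;c_1,d_1,c_2,d_2)\\
B'_j&T(b'_j;a'_1,x,a'_2,1-x)&&\\
R&T(a_1,b_1,x)&&\\
\text{vertex of }e_0&T(x;c_1,d_1,c_2,d_2)&&
\end{array} \]
The entry for $e'_{11}$ applies to both of its halves. All the other vertices and edges of $\Gamma$ receive the trivial torsor.

We check the hypothesis of Theorem~\ref{T:patch}. In a branch field, the class of a unit modulo cubes depends only on its residue. So the torsor at $A_i$ restricts at $0,1,\infty$ to
\[ T(a_i;b_1,X,b_2,1),\quad T(a_i;b_1,1,b_2,X),\quad T(a_i;b_1,X^{-1},b_2,X^{-1}). \]
By Lemma~\ref{L:T}(b), the second is $T(a_i;b_2,X,b_1,1)$. For the third, use the substitution $(x_1,y_1,x_2,y_2)\mapsto(x_1x_2,y_1,x_2,y_2/y_1)$ and then invert the four arguments; this gives $T(a_i;b_3,X,b_2^{-1},1)$. By Lemma~\ref{L:T}(a), the three torsors are thus $T(a_i,b_j,X)$ for $j=1,2,3$, as required.

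In the same way, the torsor at $B_j$ restricts on its $i$-th branch to $T(b_j,a_i,Y)$. By the ordering of the variables, $a_i$ and $b_j$ lie in a subfield $\CC((a_i^{\pm1}))((b_j^{\pm1}))$ of $F_0$. So Lemma~\ref{L:T}(d) and (b) give
\[ T(b_j,a_i,Y)\simeq T(a_i,b_j^{-1},Y)\simeq T(a_i,b_j,Y^{-1})=T(a_i,b_j,X). \]
The primed vertices are treated alike, and the redirected edges match because $a'_1=a_1$ and $b'_1=b_1$. At $R$ and at the vertex of $e_0$, we have $x=X$ modulo cubes both at $0$ and at $\infty$. At $1$, these two torsors become trivial by Lemma~\ref{L:T}(a).

We thus obtain a torsor over $\mathcal F$. Let $Q$ be a closed point of the generic fibre of $\mathcal X$. Its closure meets the closed fibre in one point, which is a node $e$ or a smooth point of a component $C_v$. The infinitesimal neighbourhoods of this closure are finite over $F_0[[t^{1/3}]]$, hence complete. So the completed local ring $\hat{\mathcal O}_Q$ contains $\mathcal O_e[1/t]$, respectively $\mathcal O_v[1/t]$. The arguments of the corresponding torsor in the table are units in this ring. Therefore our torsor extends over $\hat{\mathcal O}_Q$.

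Spread the torsor out to an open subset of the curve not containing the $q_j$, and glue in these extensions at the finitely many remaining points [BL]. After extending scalars to $K$, we get a $G$-bundle $E$ on $C_K$. The values at $q_j$ of the relevant functions $x$, $1-x$ or $X$ lie in $k^*$, so they are cubes. Hence $E_{q_j}$ is trivial, by Lemma~\ref{L:T}(a).

Finally, the embedding $\mathcal F\to K_{\CC(x)}$ given by $p_v$ extends to $\mathcal F_v$ by continuity, so $E_{p_v}$ is the torsor assigned to $v$. Comparing Lemma~\ref{L:T}(c) with equation (1) of Lemma~\ref{L:flow}, we find that $\omega=0$ and
\begin{gather*}
\rho(e_{ij})=\epsilon\,(a_i)(b_j),\qquad\rho(e'_{ij})=\epsilon\,(a'_i)(b'_j),\\
\rho(e_0)=\epsilon\,\bigl((c_1)(d_1)+(c_2)(d_2)\bigr).
\end{gather*}
Thus $\rho(e_0)^2=2\,(c_1)(d_1)(c_2)(d_2)$. By equation (2) of Lemma~\ref{L:flow},
\[ \Phi_\nu(E)=\pm(a_1)(b_1)(a_2)(b_2)(a'_2)(b'_2)(c_1)(d_1)(c_2)(d_2)(s_1)\cdots(s_5). \qedhere \]
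\end{proof}

\section{Proof of Proposition~\ref{P:upper}}

In this section, $C$ is any complex curve of genus $g\geq 3$ and $D=248(g-1)$ is the dimension of $\M_C$. Let $\Theta$ be the theta bundle on $\M_C$ attached to the adjoint representation; it is ample. The next statement combines results of [KNR] and [Fa] with the Verlinde formula ([TUY], [Fa]), in the case of $E_8$.

\begin{theorem}\label{T:verlinde}
The determinant bundle of the adjoint representation on $\Bun_G$ pulls back to the $60$-th power of the ample generator of the Picard group of the affine Grassmannian. The sections of $\Theta^{\otimes j}$ extend to sections of its $j$-th power on $\Bun_G$. With $\ell=60j$,
\[ \dim H^0(\M_C,\Theta^{\otimes j})=(\ell+30)^{8(g-1)}\sum_\chi\prod_{\alpha>0}\Bigl(2\sin\frac{\pi(\langle\chi,\alpha^\vee\rangle+\hgt\alpha)}{\ell+30}\Bigr)^{2-2g}, \]
where $\chi$ runs over the dominant weights of level at most $\ell$.
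\end{theorem}

\begin{proof}[Proof of Proposition~\ref{P:upper}]
Keep only the term $\chi=0$ and use $\sin y\leq y$. As there are $120$ positive roots, the above dimension is at least $\ell^Dc_0^{1-g}$. Hence the top self-intersection number satisfies
\[ \Theta^D\geq 60^D\,D!\;c_0^{1-g}. \tag{1} \]

Fix $E\in\M_C^{rs}$. Choose a point $p\in C$, a local parameter $z$, and a trivialization of $E$ on the formal disc at $p$. Let $e$ be a highest root vector. Regluing $E$ by $\exp(ye/z)$ gives a family of bundles over the $y$-line. It extends to the Schubert line $\PP^1$ in the affine Grassmannian, on which the ample generator has degree $1$.

The tangent vector of this family at $y=0$ is the class of $e/z$ in $H^1(C,\ad E)$. By Serre duality, it is the linear form $\varphi\mapsto\langle\varphi(p),e\rangle$ on $H^0(C,\ad E\otimes\Omega^1_C)$. The conjugates of $e$ span the Lie algebra of $G$. So we can choose $D$ distinct points and trivializations for which these vectors form a basis. Making all $D$ modifications at once, we get a morphism $(\PP^1)^D\to\Bun_G$ which is \'etale at the origin. It defines a generically finite dominant rational map $f:(\PP^1)^D\dashrightarrow\M_C$.

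Take $j$ such that $\Theta^{\otimes j}$ is very ample. By Theorem~\ref{T:verlinde}, its sections pull back to sections of $\mathcal O(60j,\ldots,60j)$. The pullbacks of $D$ general sections have at least $\deg f\cdot j^D\Theta^D$ isolated common zeros. By B\'ezout's theorem, they have at most $(60j)^DD!$ of them. Together with (1), this gives $\deg f\leq c_0^{\,g-1}$.
\end{proof}

\section*{References}
\begin{list}{}{\setlength{\leftmargin}{4.8em}\setlength{\labelwidth}{4.3em}\setlength{\itemsep}{0pt}\renewcommand{\makelabel}[1]{[#1]\hfill}}
\item[AM] Artin, M. and Mumford, D., {\it Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. {\bf 25}, 75--95, (1972).
\item[BL] Beauville, A. and Laszlo, Y., {\it Un lemme de descente}, C. R. Acad. Sci. Paris {\bf 320}, 335--340, (1995).
\item[BH$_1$] Biswas, I. and Hoffmann, N., {\it Some moduli stacks of symplectic bundles on a curve are rational}, Adv. Math. {\bf 219}, 1150--1176, (2008).
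\item[BH$_2$] Biswas, I. and Hoffmann, N., {\it Poincar\'e families of $G$-bundles on a curve}, Math. Annalen {\bf 352}, 133--154, (2012).
\item[BHH$_1$] Biswas, I., Hogadi, A. and Holla, Y.I., {\it The Brauer group of desingularization of moduli spaces of vector bundles over a curve}, arXiv:1109.4886.
\item[BHH$_2$] Biswas, I., Hogadi, A. and Holla, Y.I., {\it Unramified Brauer group of the moduli spaces of $PGL_r(\CC)$-bundles over curves}, arXiv:1205.3667.
\item[BY] Boden, H.U. and Yokogawa, K., {\it Rationality of moduli spaces of parabolic bundles}, J. London Math. Soc. {\bf 59}, 461--478, (1999).
\item[BT] Bruhat, F. and Tits, J., {\it Groupes alg\'ebriques sur un corps local III}, J. Fac. Sci. Univ. Tokyo {\bf 34}, 671--698, (1987).
\item[CGR] Chernousov, V., Gille, P. and Reichstein, Z., {\it Resolving $G$-torsors by abelian base extensions}, J. Algebra {\bf 296}, 561--581, (2006).
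\item[CO] Colliot-Th\'el\`ene, J.-L. and Ojanguren, M., {\it Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. {\bf 97}, 141--158, (1989).
\item[CS] Colliot-Th\'el\`ene, J.-L. and Sansuc, J.-J., {\it La $R$-\'equivalence sur les tores}, Ann. Scient. \'Ec. Norm. Sup. {\bf 10}, 175--229, (1977).
\item[Fa] Faltings, G., {\it A proof for the Verlinde formula}, J. Alg. Geom. {\bf 3}, 347--374, (1994).
\item[Ga] Garibaldi, S., {\it Cohomological Invariants: Exceptional Groups and Spin Groups}, Mem. Amer. Math. Soc. {\bf 200}, no. 937, 2009.
\item[GMS] Garibaldi, S., Merkurjev, A. and Serre, J.-P., {\it Cohomological Invariants in Galois Cohomology}, Amer. Math. Soc., 2003.
\item[Gi] Gille, P., {\it Invariants cohomologiques de Rost en caract\'eristique positive}, $K$-Theory {\bf 21}, 57--100, (2000).
\item[Gr] Griess, R.L., {\it Elementary abelian $p$-subgroups of algebraic groups}, Geom. Dedicata {\bf 39}, 253--305, (1991).
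\item[HHK] Harbater, D., Hartmann, J. and Krashen, D., {\it Local-global principles for torsors over arithmetic curves}, Amer. J. Math. {\bf 137}, 1559--1612, (2015).
\item[KS] King, A. and Schofield, A., {\it Rationality of moduli of vector bundles on curves}, Indag. Math. {\bf 10}, 519--535, (1999).
\item[KMRT] Knus, M.-A., Merkurjev, A., Rost, M. and Tignol, J.-P., {\it The Book of Involutions}, Amer. Math. Soc., 1998.
\item[KNR] Kumar, S., Narasimhan, M.S. and Ramanathan, A., {\it Infinite Grassmannians and moduli spaces of $G$-bundles}, Math. Annalen {\bf 300}, 41--75, (1994).
\item[LM] Laumon, G. and Moret-Bailly, L., {\it Champs Alg\'ebriques}, Springer, 2000.
\item[P] Platonov, V.P., {\it The Tannaka-Artin problem and reduced $K$-theory}, Math. USSR Izv. {\bf 10}, 211--243, (1976).
\item[Sa] Saltman, D.J., {\it Retract rational fields and cyclic Galois extensions}, Israel J. Math. {\bf 47}, 165--215, (1984).
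\item[Sc] Schreieder, S., {\it Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. {\bf 32}, 1171--1199, (2019).
\item[TW] Tignol, J.-P. and Wadsworth, A.R., {\it Value Functions on Simple Algebras, and Associated Graded Rings}, Springer, 2015.
\item[TUY] Tsuchiya, A., Ueno, K. and Yamada, Y., {\it Conformal field theory on universal family of stable curves with gauge symmetries}, Adv. Stud. Pure Math. {\bf 19}, 459--566, (1989).
\item[V] Voevodsky, V., {\it On motivic cohomology with $\ZZ/l$-coefficients}, Ann. of Math. {\bf 174}, 401--438, (2011).
\end{list}

\end{document}
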